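\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amscd}

\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\swapnumbers
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Proposition}[subsection]{Proposition}

\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\ee}{\mathbf e}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Completeness of Riemann's theta relations]
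{Completeness of Riemann's Theta Relations \\ in Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In every genus $g$ and every degree $n\geq 6g+16$, the polynomial relations among theta constants with dyadic characteristics are shown to follow from Riemann's quartic relations and the obvious linear ones. In particular, Mumford's $2$-adic compactification of the moduli space of abelian varieties is reduced in characteristic zero. In the same range of degrees, Mumford's question on the relations among theta constants with arbitrary rational characteristics is answered affirmatively.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\mathfrak H_g$ be the Siegel upper half space of genus $g\geq1$ and put $\ee(z)=\exp(2\pi iz)$. The {\it theta constant} with characteristic $a,b\in\Q^g$ is the function
$$
\theta[a,b](\tau)=\sum_{x\in a+\Z^g}\ee\left(\tfrac12\,x\tau\,{}^tx+x\cdot b\right)\qquad(\tau\in\mathfrak H_g).
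$$
These functions satisfy the linear relations
\begin{equation}\tag{L}
\theta[a+k,b+l]=\ee(a\cdot l)\,\theta[a,b]\quad(k,l\in\Z^g),\qquad \theta[-a,-b]=\theta[a,b]
\end{equation}
and {\it Riemann's quartic relations}
\begin{equation}\tag{R}
\prod_{i=1}^4\theta[a_i,b_i]=2^{-g}\!\!\sum_{c,d\in\{0,\frac12\}^g}\!\!\ee\big(2d\cdot(a-c)\big)\prod_{i=1}^4\theta[a_i-a+c,\,b_i-b+d],
\end{equation}
where $a=\frac12\sum a_i$ and $b=\frac12\sum b_i$. It is a classical problem to decide how far these account for all the polynomial relations among theta constants. For half-integral characteristics they do so in genus at most two, by Igusa's work (see the introduction of \cite{FS}); the general problem is recorded as unsolved in \cite{FGS}. See \cite{RR} for a recent treatment of the ideal generated by (L) and (R) at a finite level.

The fundamental results in arbitrary genus are due to Mumford \cite{M1}. He takes all the {\it dyadic} characteristics $a,b\in\Z[\frac12]^g$ at once and considers the scheme $\overline M_\infty$ defined by the homogeneous equations (L) and (R). He proves that the moduli space of abelian varieties with a $2$-adic level structure is an open subscheme of $\overline M_\infty$, and describes the remaining geometric points as a Satake boundary. This does not determine the scheme structure along the boundary, and so does not decide whether (L) and (R) give all the relations of large degree. Our first theorem shows that they do.

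\begin{theoremA}[Theorem \ref{6.3}]
Let $n\geq 6g+16$. Every homogeneous relation of degree $n$ among the theta constants of genus $g$ with dyadic characteristics belongs to the ideal generated by {\rm (L)} and {\rm (R)}. In particular, the scheme $\overline M_\infty$ over $\C$ is reduced and irreducible.
\end{theoremA}

Riemann's relation comes from an orthogonal matrix of size four, and any rational orthogonal matrix gives a relation in the same way. Let $R$ be a subring of $\Q$ containing $\frac12$. A form of degree $n$ in the theta constants with characteristics in $R^g$ can be written as
$$
\theta(\varphi)(\tau)=\sum_{x\in R^{n\times g}}\varphi(x)\,\ee\left(\tfrac12\tr(x\tau\,{}^tx)\right),
$$
where $\varphi$ belongs to the space $\cS(R^{n\times g})$ of periodic functions with bounded denominators (see \ref{1.1}). This sum is unchanged when $\varphi$ is translated by an element of $O_n(R)$. Mumford asked whether, for $R=\Q$, these {\it generalized Riemann relations} are the only ones \cite[Chapter II, \S6]{M2}. We prove this in large degree, for every $R$.

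\begin{theoremB}[Theorem \ref{6.2}]
Let $n\geq 6g+16$. The kernel of $\theta$ on $\cS(R^{n\times g})$ is spanned by the differences $\varphi-\gamma\varphi$ with $\gamma\in O_n(R)$.
\end{theoremB}

Theorem A is deduced from the case $R=\Z[\frac12]$. The case $R=\Q$ also shows that every relation of degree at least $6g+16$ among theta constants with rational characteristics follows from relations of degree at most four.

Two limitations should be stated. First, we do not treat the degrees below $6g+16$, and we do not claim that this bound is optimal. Some restriction is to be expected, since vanishing central $L$-values produce linear relations among ternary theta series \cite{BS}. Second, the derivation of a given relation may use characteristics with larger denominators than those occurring in it. Thus Theorem A concerns Mumford's tower, and not the ideal at a fixed finite level.

For the proof, we decompose the $O_n(R)$-coinvariants of $\cS(R^{n\times g})$ according to the automorphic representations $\pi$ of the definite orthogonal group. The contribution of $\pi$ is a product of full local theta lifts, and two things have to be shown. The local one is that each full lift is parabolically induced from an irreducible representation. We obtain this from the doubling filtration of Kudla and Rallis \cite{KR} and Casselman's relation between Jacquet modules and matrix coefficients \cite{C}. The global one is that every contributing $\pi$ has a non-zero global theta lift. This is the main difficulty: for $R=\Z[\frac12]$ we know only that $\pi$ is a theta lift at the single prime $2$.

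A similar passage from one place to a global theta lift was made, for the real place, by Bergeron, Millson and M{\oe}glin \cite{BMM}. They use Arthur's classification to produce a pole of the standard $L$-function, and then apply the criterion of M{\oe}glin \cite{Mo} and Ginzburg, Jiang and Soudry \cite{GJS}. We use the same criterion but reach the pole differently. A slowly decaying matrix coefficient at $2$ forces a partial Euler product to vanish, an idea borrowed from Luo, Rudnick and Sarnak \cite{LRS}. Hence $\pi$ is far from tempered at infinitely many primes. The theory of rank of Howe \cite{H} and Li \cite{Li1,Li2}, together with the weak transfer of Cai, Friedberg and Kaplan \cite{CFK}, then spreads this to almost all primes. No trace formula is used.

Here is the plan of the paper. Section \ref{S1} relates (L) and (R) to generators of the orthogonal group. In section \ref{S2} we determine the full local theta lifts (Proposition \ref{2.6}). Section \ref{S3} contains two lemmas on unitary representations of low rank, which are applied to Satake parameters in section \ref{S4}. The non-vanishing of global theta lifts (Theorem \ref{5.2}) is the subject of section \ref{S5}. Theorems A and B are proved in section \ref{S6}, and section \ref{S7} gives two examples.

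\section{Theta constants and orthogonal matrices}\label{S1}

We begin by expressing polynomials in theta constants through functions on matrices, following \cite{M2}, and by finding generators of $O_n(R)$.

\subsection{}\label{1.1}
Let $\Sigma$ be the set of primes invertible in $R$, so that $2\in\Sigma$. Let $\A_\Sigma$ be the restricted product of the $\Q_p$ for $p\in\Sigma$. We write $\cS(R^k)$ for the space of restrictions to the dense subgroup $R^k$ of the locally constant compactly supported functions on $\A_\Sigma^k$. For $a,b\in R^g$, put
$$
f_{a,b}(x)=\ee(x\cdot b)\,1_{a+\Z^g}(x).
$$
These functions form a basis of $\cS(R^g)$ as $a$ and $b$ run over representatives of $(R/\Z)^g$. Hence the symmetric algebra $\cP$ of $\cS(R^g)$ is the polynomial ring in symbols $\theta[a,b]$ modulo the first relation of (L). The second relation of (L) identifies $f(x)$ with $f(-x)$.

The $n$-th tensor power of $\cS(R^g)$ is $\cS(R^{n\times g})$, the factors corresponding to the rows. The group $O_n(R)$ acts on it by $(\gamma\varphi)(x)=\varphi(\gamma^{-1}x)$. The homogeneous part $\cP_n$ is its space of coinvariants under the permutation matrices. The map $\theta$ of the introduction induces on $\cP_n$ the evaluation of polynomials at the theta constants.

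\subsection{}\label{1.2}
Let $T\in O_4(\Z[\frac12])$ be the reflection $(Ty)_i=y_i-\frac12\sum_jy_j$. A vector $y$ lies in $T\Z^4$ if and only if, for some $c\in\{0,\frac12\}$, all the $y_i$ lie in $c+\Z$ and $\sum y_i\in 2c+2\Z$. Therefore
$$
1_{T\Z^4}(y)=\frac12\sum_{c,d\in\{0,\frac12\}}\ee\Big(d\big(\textstyle\sum_i y_i-2c\big)\Big)\displaystyle\prod_{i=1}^4 1_{c+\Z}(y_i).
$$
Apply this to each of the $g$ columns. For $\varphi=\bigotimes_{i=1}^4f_{a_i,b_i}$ we obtain
$$
T\varphi=2^{-g}\sum_{c,d\in\{0,\frac12\}^g}\ee\big(2d\cdot(a-c)\big)\bigotimes_{i=1}^4f_{a_i-a+c,\,b_i-b+d}.
$$
Thus (R) is the relation $\theta(\varphi-T\varphi)=0$.

\begin{Lemma}\label{1.3}
Let $n\geq4$, and embed $O_4$ in $O_n$ by the first four coordinates.

$(1)$ The group $O_n(\Z[\frac12])$ is generated by $T$ and the signed permutation matrices.

$(2)$ The group $O_n(R)$ is generated by $O_4(R)$ and the permutation matrices.
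\end{Lemma}
\begin{proof}
By induction on $n$, it suffices in both cases to move an arbitrary unit vector $v$ to a coordinate vector by the given generators.

(1) This is known (see \cite{AGR}). Write $v=2^{-k}y$ with $y\in\Z^n$. If $k\geq1$, then $\sum y_i^2=4^k$ shows that the number of odd $y_i$ is divisible by $4$. Divide them into groups of four, and change signs so that each group has sum $2$ modulo $4$. Applying $T$ to each group makes all the entries even, which lowers $k$. For $k=0$ the assertion is clear.

(2) We may assume $n\geq5$. Write $v=y/d$ with $y\in\Z[\frac12]^n$ and $d$ odd, positive and minimal. By (1), it suffices to lower $d$ when $d>1$, and we may use $O_n(\Z[\frac12])$ freely. Let $p$ divide $d$. Since $\Z_p^4$ contains a hyperbolic plane, Witt's theorem gives $k\in O_n(\Z_p)$ with $ky\in\Z_p^4$. The stabilizer of $ky$ contains the orthogonal group of a unimodular lattice of rank $n-2$, so we may take $k$ in the image of $\mathrm{Spin}_n(\Z_p)$. As $\mathrm{Spin}_n$ is isotropic over $\Q_2$, strong approximation allows us to assume that
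$$
y=(y_0,p^2y_1),\qquad y_0\in\Z[\tfrac12]^4,\quad y_1\in\Z[\tfrac12]^{n-4}.
$$
Regard $y_0$ as a quaternion. It is not divisible by $p$, and its norm is divisible by $p^2$. One-sided ideals of the Hurwitz order are principal, so $y_0=\alpha y_0'\beta$, where $\alpha,\beta,y_0'$ have coordinates in $\Z[\frac12]$ and $\alpha,\beta$ have norm $p$. The element $x\mapsto\bar\alpha x\bar\beta/p$ of $O_4(R)$ sends $v$ to $(y_0',py_1)/(d/p)$.
\end{proof}

\section{Full local theta lifts}\label{S2}

From now on we assume $n\geq 6g+16$. The aim of this section is to show that once a full theta lift has a unitary quotient, it is irreducible and the following lifts in the tower are induced from it.

\subsection{}\label{2.1}
Let $V=\Q^n$ with the standard inner product, $Q(x)=\frac12(x,x)$ and $G=O(V)$. The reflection in $x$ is denoted by $s_x$. In this section and the next, $p$ is a fixed prime. Put $V_p=V\otimes\Q_p$, $G_p=G(\Q_p)$ and $K_p=O_n(\Z_p)$. The Witt index $\nu$ of $V_p$ satisfies
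\begin{equation}\label{witt}
\nu\geq 3g+6,\qquad\text{and}\qquad \nu\geq 3g+7\quad\text{if $p$ is odd.}
\end{equation}
Fix isotropic vectors $u,u'\in V_p$ with $(u,u')=1$. For $t\in\Q_p^\times$, let $a(t)\in G_p$ multiply $u$ by $t$ and $u'$ by $t^{-1}$, and fix their orthogonal complement.

Representations are smooth, and a unitary one is identified with its space of smooth vectors. Parabolic induction and Jacquet modules are unnormalized unless otherwise stated. Every irreducible representation of $G_p$ is self-dual \cite[Chapter 4]{MVW}. For odd $p$, it is called {\it spherical} if it has a non-zero $K_p$-fixed vector $v^0$, which is then unique up to a scalar.

The group $G_p$ is generated by reflections, and the conjugacy class of $s_x$ depends only on $Q(x)$ modulo squares. In particular, all characters of $G_p$ are quadratic.

\subsection{}\label{2.2}
Let $W_m$ be the symplectic space over $\Q_p$ with symplectic basis $w_1,\dots,w_m$, $w_1',\dots,w_m'$, and $M_m$ the metaplectic double cover of $Sp(W_m)$. Let $P_k\subset M_m$ be the stabilizer of $\langle w_1,\dots,w_k\rangle$. The Weil representation $\omega$ of $M_m$ on $\cS_m=C_c^\infty(V_p^m)$ commutes with the linear action of $G_p$. The Siegel parabolic subgroup $P_m$ acts by the operators
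$$
\varphi(x)\mapsto\zeta\,|\det A|^{n/2}\varphi(xA),\qquad
\varphi(x)\mapsto\psi_p\big(\tfrac12\tr(B\,{}^txx)\big)\varphi(x),
$$
where $\zeta$ is a character of $P_m$ of finite order and $\psi=\prod\psi_v$ is the standard character of $\A/\Q$. For an irreducible representation $\pi$ of $G_p$, the {\it full theta lift} is the $M_m$-module of coinvariants
$$
\Theta_m(\pi)=(\cS_m\otimes\pi)_{G_p}.
$$
It is non-zero if and only if $\pi$ is a quotient of $\cS_m$.

For $r\leq m$, let $\res:\cS_m\to\cS_r$ be the map which sets the first $m-r$ columns equal to zero. It is $P_{m-r}$-equivariant, where on $\cS_r$ the unipotent radical acts trivially, $GL_{m-r}$ acts by $\zeta|\det|^{n/2}$ and $M_r$ acts by $\omega$. It induces a map $\res:\Theta_m(\pi)\to\Theta_r(\pi)$.

We shall use the following known results.
\begin{enumerate}
\item[(T1)] If $\Theta_m(\pi)$ and $\Theta_m(\pi')$ have a common irreducible quotient, then $\pi\simeq\pi'$ (Howe duality, \cite{GT}).
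\item[(T2)] The map sending $\varphi$ to the function $h\mapsto(\omega(h)\varphi)(0)$ induces an injection of $(\cS_m)_{G_p}$ into $I_m=\Ind_{P_m}^{M_m}(\zeta|\det|^{n/2})$ (\cite{Ra}, \cite[Chapter 3]{MVW}).
\item[(T3)] For odd $p$, the $M_m$-module $\cS_m^{K_p}$ is generated by the characteristic function $\varphi^0$ of $\Z_p^{n\times m}$ (Howe; see \cite[Chapter 5]{MVW}).
\end{enumerate}

For $m\leq\nu$, the injection in (T2) is an isomorphism. Indeed, $x\mapsto{}^txx$ is then a submersion from the linearly independent $m$-tuples onto the space of symmetric matrices. So the image contains all sections with compact support in the big cell, and these generate $I_m$.

If $\pi$ is spherical, (T3) shows that the class $\xi^0$ of $\varphi^0\otimes v^0$ generates $\Theta_m(\pi)$. Thus $\xi^0\neq0$ whenever $\Theta_m(\pi)\neq0$.

\begin{Lemma}\label{2.3}
Let $\pi$ be an irreducible representation and $\chi$ a character of $G_p$. Suppose that $\Theta_r(\pi\otimes\chi)\neq0$ for some $r\leq g+1$.

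$(1)$ If $\Theta_g(\pi)\neq0$, then $\chi=1$.

$(2)$ If $p$ is odd and $\pi$ is spherical, then $\chi$ is trivial on $K_p$.
\end{Lemma}
\begin{proof}
(1) The character $\chi$ is a quotient of $\pi\otimes(\pi\otimes\chi)$, hence of $\cS_{g+r}$. By \cite[6.9, 6.15]{BZ}, some $G_p$-orbit in $V_p^{g+r}$ carries a non-zero $\chi$-equivariant distribution. On the stabilizer of a point $x$ of this orbit, $\chi$ is then positive, hence trivial. The orthogonal complement of the columns of $x$ contains a non-degenerate subspace of dimension $n-2(g+r)\geq4$. This subspace represents every square class, so $\chi$ is trivial on all reflections.

(2) There is a non-zero $\varphi\in\cS_r$ on which $K_p$ acts by $\chi$. If $\varphi(x)\neq0$, then $\chi$ is trivial on the stabilizer of $x$ in $K_p$. The columns of $x$ are orthogonal to a unimodular sublattice of $\Z_p^n$ of rank $n-2r\geq2$, which represents all units. The claim follows, because $K_p$ is generated by the $s_y$ with $y\in\Z_p^n$ and $Q(y)$ a unit.
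\end{proof}

The next lemma is a standard part of Casselman's theory \cite[\S4.1]{C}.

\begin{Lemma}\label{2.4}
Let $E$ be an admissible representation of $G_p$ or $M_m$, $P=LU$ a parabolic subgroup, and $z$ a central element of $L$ which strictly contracts $U$. If $\lambda$ is an eigenvalue of $z$ on the Jacquet module $E_U$, then there are $v\in E$ and $v'\in E^\vee$ with $\langle z^kv,v'\rangle=\lambda^k$ for all $k\geq0$. In particular, $|\lambda|\leq1$ if $E$ is unitary.
\end{Lemma}
\begin{proof}
Take a compact open subgroup $K$ with an Iwahori factorization, such that $K\cap L$ fixes an eigenvector for $\lambda$. Let $e_K$ be the projection onto $E^K$. On $E^K$ we have $(e_Kz)^k=e_Kz^k$, and the surjection $E^K\to(E_U)^{K\cap L}$ intertwines $e_Kz$ with $z$. Hence $e_Kz$ has an eigenvector $v\in E^K$ with eigenvalue $\lambda$. Take a $K$-fixed $v'$ with $\langle v,v'\rangle=1$.
\end{proof}

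For $1\leq k\leq m$, let $z_k\in M_m$ be a lift of the element which multiplies $w_1,\dots,w_k$ by $p$ and $w_1',\dots,w_k'$ by $p^{-1}$, and fixes the other basis vectors.

\begin{Lemma}\label{2.5}
Let $1\leq k\leq m\leq g+1$. Let $\rho$ be a representation of $P_k$, trivial on the unipotent radical, on which $z_k^N$ acts by the scalar $p^{-Nkn/2}$ for some $N\geq1$. Then $\Ind_{P_k}^{M_m}\rho$ has no irreducible unitary quotient.
\end{Lemma}
\begin{proof}
We may take $N$ even, so that $z_k^N$ is central in the Levi subgroup. If $\sigma$ is such a quotient, then $\sigma^\vee$ embeds in $\Ind_{P_k}^{M_m}(\delta\rho^\vee)$, where $\delta=|\det|^{2m-k+1}$ is the modulus character. By Frobenius reciprocity, $z_k^N$ has the eigenvalue $p^{Nk(n/2-2m+k-1)}$ on the Jacquet module of $\sigma^\vee$. This exceeds $1$ since $n>4m$, contrary to Lemma \ref{2.4}.
\end{proof}

\begin{Proposition}\label{2.6}
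Let $\pi$ be an irreducible representation of $G_p$ and $0\leq r\leq m\leq g+1$. Suppose that $\Theta_r(\pi)$ has an irreducible unitary quotient $\sigma$.

$(1)$ The representation $\Theta_r(\pi)$ is irreducible.

$(2)$ The map $\xi\mapsto\big(h\mapsto\res(h\xi)\big)$ is an isomorphism
$$
\Theta_m(\pi)\stackrel{\simeq}{\longrightarrow}\Ind_{P_{m-r}}^{M_m}\Theta_r(\pi).
$$

$(3)$ If $r<m$, then $\Theta_m(\pi)$ has no irreducible unitary quotient.
\end{Proposition}
\begin{proof}
Identify $W_m\oplus W_r$ with $W_{m+r}$ and $\cS_m\otimes\cS_r$ with $\cS_{m+r}$. For a module $E$ over the second factor $M_r$, put $E_\sigma=(E\otimes\sigma^\vee)_{M_r}$. This functor is right exact, and the dual of $E_\sigma$ is $\Hom_{M_r}(E,\sigma)$. The hypothesis gives a surjection $(\cS_r)_\sigma\to\pi^\vee\simeq\pi$. Since $m+r\leq\nu$, we obtain from (T2) a surjection
\begin{equation}\label{surj}
(I_{m+r})_\sigma=\big(\cS_m\otimes(\cS_r)_\sigma\big)_{G_p}\longrightarrow\Theta_m(\pi),
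\end{equation}
which is compatible with $\res$.

As in \cite{KR}, regard $I_{m+r}$ as the space of sections of a line bundle on the variety of Lagrangian subspaces $L\subset W_m\oplus W_r$. An element $h$ stabilizing $L$ acts on the fibre at $L$ by $|\det(h|_L)|^{n/2}$ times a root of unity of bounded order. Stratify the variety by
$$
\Omega_k=\{L\mid\dim(L\cap W_r)=k\}\qquad(0\leq k\leq r),
$$
and let $J_m\subset I_{m+r}$ be the space of sections with compact support in the open stratum $\Omega_0$.

Let $k\geq1$. Through $L\mapsto L\cap W_r$, the $M_r$-module of compactly supported sections on $\Omega_k$ is $\Ind_{P_k}^{M_r}\rho$, where $\rho$ consists of such sections on the fibre over $Y=\langle w_1,\dots,w_k\rangle\subset W_r$. Each $L$ in this fibre satisfies $Y\subset L\subset W_m\oplus Y^\perp$. The element $z_k$ and the unipotent radical of $P_k$ act trivially on $(W_m\oplus Y^\perp)/Y$. So they stabilize $L$, and their determinants on $L$ and on $Y$ agree. Hence $\rho$ satisfies the hypothesis of Lemma \ref{2.5}, and $(\Ind_{P_k}^{M_r}\rho)_\sigma=0$. It follows from \eqref{surj} that
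$$
(J_m)_\sigma\longrightarrow\Theta_m(\pi)
$$
is surjective.

Consider first $m=r$. Then $\Omega_0$ consists of the graphs of anti-isometries of $W_r$, and each of the two symplectic groups acts on it simply transitively. Thus $(J_r)_\sigma$ is identified with the space of $\sigma^\vee$, and the operators by which the first factor acts are, up to scalars, exactly the operators $\sigma^\vee(h)$. So $(J_r)_\sigma$ is irreducible. As $\Theta_r(\pi)\neq0$, the map $(J_r)_\sigma\to\Theta_r(\pi)$ is an isomorphism. This proves (1).

For general $m$, the map $L\mapsto L\cap W_m$ fibres $\Omega_0$ over the variety of isotropic subspaces of $W_m$ of dimension $m-r$. The fibre over $\langle w_1,\dots,w_{m-r}\rangle$ is the open stratum for $W_r\oplus W_r$, and restriction of sections to it is induced by $\res\otimes\mathrm{id}$. Hence $J_m\simeq\Ind_{P_{m-r}}^{M_m}J_r$. Induction in the first factor commutes with coinvariants in the second, so we have a commutative diagram
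$$
\begin{CD}
(J_m)_\sigma @>{\simeq}>> \Ind_{P_{m-r}}^{M_m}(J_r)_\sigma\\
@VVV @VV{\simeq}V\\
\Theta_m(\pi) @>>> \Ind_{P_{m-r}}^{M_m}\Theta_r(\pi).
\end{CD}
$$
The left arrow is surjective, so all four arrows are isomorphisms. This proves (2), and (3) follows from (2) and Lemma \ref{2.5}.
\end{proof}

\section{Unitary representations of low rank}\label{S3}

Here we compare the rank of a unitary representation of $G_p$ with the decay of its matrix coefficients along $a(t)$. Both directions of the comparison will be needed.

\subsection{}\label{3.1}
Let $X\subset V_p$ be a maximal isotropic subspace. The centre of the unipotent radical of its stabilizer is $\Lambda^2X$, whose characters are parametrized by the alternating forms on $X$. A unitary representation $\pi$ of $G_p$ therefore has a spectral measure on the space of these forms. It has {\it rank $2r$} if this measure is concentrated on the forms of rank $2r$. We use the following results of Li \cite{Li1,Li2}, which extend those of Howe \cite{H}.
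\begin{enumerate}
\item[(U1)] Let $2r<\nu$, and let $\sigma$ be an irreducible unitary representation of $M_r$ which is genuine exactly when $n$ is odd. The integral
$$
(\varphi\otimes y,\varphi'\otimes y')=\int_{M_r}(\omega(h)\varphi,\varphi')\,(\sigma(h)y,y')\,dh
$$
converges absolutely and defines a non-zero positive semi-definite form on $\cS_r\otimes\sigma$. The quotient by its radical is an irreducible unitary representation $\pi(\sigma)$ of $G_p$. This holds for any quadratic space of Witt index $\nu$.
\item[(U2)] Let $2r\leq\nu-4$, and let $\pi$ be irreducible and unitary. If the forms of rank $2r$ have non-zero spectral measure, then $\pi$ has rank $2r$, and $\pi\simeq\pi(\sigma)\otimes\chi$ for some $\sigma$ as in (U1) and some character $\chi$ of $G_p$.
\end{enumerate}
By \eqref{witt}, both apply to all $r\leq g+1$. Note that $\sigma^\vee$ is a quotient of $\Theta_r(\pi(\sigma))$.

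\begin{Lemma}\label{3.2}
Let $\pi$ be an irreducible unitary representation of $G_p$ with $\Theta_g(\pi)\neq0$. Then $\pi$ has rank $2r$ for some $r\leq g$, and the following hold.

$(1)$ The representation $\Theta_r(\pi)$ has an irreducible unitary quotient.

$(2)$ For some $v\in\pi$, the function $|t|^{-r}(\pi(a(t))v,v)$ has a non-zero limit as $t\to0$.
\end{Lemma}
\begin{proof}
In the mixed model attached to $X$, the space $\cS_g$ consists of vector-valued functions on $\Hom(X,W_g)$. At each point, $\Lambda^2X$ acts through the pull-back of the symplectic form, which has rank at most $2g$. So a test function on $\Lambda^2X$ whose Fourier transform is supported on forms of larger rank annihilates $\cS_g$, hence $\pi$. By (U2), $\pi$ has rank $2r\leq2g$ and $\pi\simeq\pi(\sigma)\otimes\chi$. Lemma \ref{2.3} (1) gives $\chi=1$, whence (1).

Let $V'$ be the orthogonal complement of $u,u'$, and $\omega'$ the Weil representation attached to $V'$. In the mixed model
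$$
\cS_r\simeq C_c^\infty(W_r)\otimes C_c^\infty(V'^{\,r}),
$$
the group $M_r$ acts linearly on the first factor and by $\omega'$ on the second. The element $a(t)$ acts on the first factor by $\varphi_1(w)\mapsto|t|^r\varphi_1(tw)$. For the image $v$ of $\varphi_1\otimes\varphi_2\otimes y$, the function in (2) is therefore
$$
\int_{M_r}\Big(\int_{W_r}\varphi_1(th^{-1}w)\overline{\varphi_1(w)}\,dw\Big)(\omega'(h)\varphi_2,\varphi_2)\,(\sigma(h)y,y)\,dh.
$$
The inner integral is uniformly bounded, and tends to $\varphi_1(0)\int\overline{\varphi_1}$ for each $h$. Since (U1) applies to $V'$, dominated convergence shows that the limit is
$$
\varphi_1(0)\int\overline{\varphi_1}\cdot(\varphi_2\otimes y,\varphi_2\otimes y).
$$
This is non-zero for suitable $\varphi_1$, $\varphi_2$ and $y$.
\end{proof}

\subsection{}\label{3.3}
Let $p$ be odd. For an unramified representation $\pi$ of an orthogonal, symplectic, metaplectic or general linear group, let $c(\pi)$ be the multiset of eigenvalues of its Satake parameter in the standard representation. Thus $L(s,\pi)=\prod_{\alpha\in c(\pi)}(1-\alpha p^{-s})^{-1}$. We call the numbers $\log_p|\alpha|$ the {\it exponents} of $\pi$, and denote the largest by $\kappa(\pi)$. For $k\in\frac12\Z$, put
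$$
D(k)=\{p^k,p^{k-1},\dots,p^{-k}\},
$$
which is understood to be empty if $k<0$. Unions are taken with multiplicities, and $\lambda\,c$ denotes the multiset $c$ with each element multiplied by $\lambda$.

Let $\pi$ be a spherical representation of the orthogonal group of a unimodular lattice of rank $N$, and $\sigma$ an irreducible quotient of its theta lift to $M_m$. Then $\sigma$ is unramified and
\begin{equation}\label{satake}
c(\pi)\cup D(m-\tfrac N2)=\epsilon\,c(\sigma)\cup D(\tfrac N2-m-1),
\end{equation}
where $\epsilon=\pm1$ is the value at $p$ of a quadratic character determined by the discriminant (\cite{Ra}, \cite{Ku}, \cite[Chapter 5]{MVW}).

An unramified representation is a Langlands quotient of a dominant principal series (see \cite[10.4]{Bo}), so it embeds in an antidominant one. Thus, for a spherical representation $\pi$ of $G_p$, the element $a(p)$ has an eigenvalue of absolute value
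\begin{equation}\label{eigen}
p^{\kappa(\pi)-(n/2-1)}
\end{equation}
on the Jacquet module along the stabilizer of $\Q_pu$. The same remark for $M_r$, combined with Lemma \ref{2.4}, gives the usual bound $r$ for the exponents of an unramified unitary representation of $M_r$.

\begin{Lemma}\label{3.4}
Let $p$ be odd, and $\pi$ an irreducible unitary spherical representation of $G_p$ with $\kappa(\pi)>\frac n2-g-3$. Then there are an integer $r$ with $0\leq r\leq g+1$ and a sign $\epsilon$ such that
$$
c(\pi)=\epsilon\,D(\tfrac n2-r-1)\cup B,
$$
where every element of $B$ has absolute value at most $p^r$. In particular, $\kappa(\pi)=\frac n2-r-1$.
\end{Lemma}
\begin{proof}
Put $k=g+2$. Suppose first that the spectral measure of $\pi$ is concentrated on forms of rank at least $2k$. We derive a contradiction by restricting to a Heisenberg group, as in \cite{H}.

Choose $X_0\subset X$ of dimension $2k$. The forms of a given rank constitute one $GL(X)$-orbit, and the spectral measure is quasi-invariant. Hence almost every form is non-degenerate on $X_0$. Write $V_p=X_0\oplus V'\oplus X_0^*$, and let $U$ be the unipotent radical of the stabilizer of $X_0$. Its centre $\Lambda^2X_0$ is central in $O(V')\ltimes U$, and a non-degenerate character of this centre determines the Heisenberg group of $X_0\otimes V'$. By the Stone--von Neumann theorem, $\pi|_{O(V')}$ is a direct integral of representations $L^2(V'^{\,k})\otimes\rho$ with $\rho$ unitary.

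Since $\nu\geq3k+1$ by \eqref{witt}, the space $V'$ contains a split subspace $V''$ of dimension $2k+2$. We may assume that $u,u'\in V''$. Consider a torus element of $SO(V'')$ with eigenvalues $t_i^{\pm1}$, where $|t_1|\leq\dots\leq|t_{k+1}|\leq1$. The matrix coefficients of Schwartz functions in $L^2(V'^{\,k})$ at this element are bounded by a constant times
$$
\prod_i|t_i|^k\leq\prod_i|t_i|^{k+1-i},
$$
and the right hand side is the square root of the modulus character. So these coefficients lie in $L^{2+\varepsilon}(SO(V''))$ for all $\varepsilon>0$, and $L^2(V'^{\,k})$ is tempered for $SO(V'')$ by \cite[Theorem 1]{CHH}. Tensor products with unitary representations and direct integrals preserve temperedness, so $\pi|_{SO(V'')}$ is tempered. By \cite[Theorem 2]{CHH}, every smooth matrix coefficient of $\pi$ is $O(|t|^{k-\varepsilon})$ at $a(t)$ as $t\to0$. Now Lemma \ref{2.4} and \eqref{eigen} give $\kappa(\pi)\leq\frac n2-1-k$, contrary to the hypothesis.

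Therefore (U2) gives $\pi\simeq\pi(\sigma)\otimes\chi$, with $\sigma$ a unitary representation of $M_r$ and $r\leq g+1$. By Lemma \ref{2.3} (2), $\chi$ is trivial on $K_p$. So $\pi(\sigma)$ is spherical and $c(\pi)=\chi(a(p))\,c(\pi(\sigma))$. The lemma follows from \eqref{satake} and the bound on the exponents of $\sigma$.
\end{proof}

\section{From the prime $2$ to almost all primes}\label{S4}

Let $\cA$ be the space of locally constant functions on the compact space $G(\Q)\backslash G(\A_f)$. It is a direct sum, with finite multiplicities, of irreducible unitary representations $\pi=\bigotimes'\pi_p$. We regard these as cuspidal automorphic representations of $G(\A)$ which are trivial on $G(\RR)$. We show in this section that a condition on $\pi_2$ controls the Satake parameters of $\pi$.

\begin{Proposition}\label{4.1}
Let $\pi\subset\cA$ be irreducible with $\Theta_g(\pi_2)\neq0$. Then $\kappa(\pi_p)>\frac n2-g-3$ for infinitely many $p$.
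\end{Proposition}
\begin{proof}
Let $\widetilde G$ be the orthogonal group of the sum of $V$ and a hyperbolic plane with hyperbolic basis $e,e'$. The stabilizer $\widetilde P$ of the line through $e$ has Levi factor $GL_1\times G$. Its unipotent radical consists of the elements $\mathbf n(x)$, $x\in V$, with $\mathbf n(x)e'=e'+x-Q(x)e$. Let $w$ interchange $e,e'$ and fix $V$. On the normalized induction of $|\cdot|^s\otimes\pi$, consider the intertwining operator
$$
(M(s)f)(h)=\int_{V(\A)}f(w\mathbf n(x)h)\,dx.
$$
It has a meromorphic continuation whose poles in $\re s>0$ are all real \cite[IV.3.11]{MW}. (As $\widetilde P$ meets both components of $\widetilde G$, this follows from the statement for the identity component.)

Suppose that the proposition fails. Choose a finite set of primes $S\ni2$ outside which $\pi_p$ is spherical with $\kappa(\pi_p)\leq\frac n2-g-3$. We evaluate $M(s)$ on a factorizable holomorphic section.

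At the real place and at $p\notin S$, take the spherical sections and evaluate at the identity. The real factor is $\Gamma(s)/\Gamma(s+\frac n2)$, up to an entire function without zeros. The primes outside $S$ contribute $L^S(s,\pi)/L^S(s+1,\pi)$, multiplied by $\zeta^S(2s)/\zeta^S(2s+1)$ if $n$ is odd \cite{La1}. By the choice of $S$, these Euler products converge absolutely for $\re s>\frac n2-g-2$. So they are holomorphic and non-zero there.

At $p\in S$, take the section supported in the big cell with $f(w\mathbf n(y))=\varphi(y)v$, where $\varphi\in C_c^\infty(V_p)$ and $v\in\pi_p$. For $Q(x)\neq0$, we have $w\mathbf n(x)w=b\,w\mathbf n(y)$, where $y=-x/Q(x)$ and $b\in\widetilde P$ has Levi component $(-Q(x)^{-1},s_x)$. Changing the variable from $x$ to $y$ gives
\begin{equation}\label{inter}
(M_p(s)f)(w)=\int_{V_p}\varphi(y)\,|Q(y)|^{s-n/2}\,\pi_p(s_y)v\,dy.
\end{equation}
For $p\neq2$, let $\varphi$ be the characteristic function of a small neighbourhood of an anisotropic vector. Then \eqref{inter} is an exponential function of $s$ times a fixed non-zero vector.

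For $p=2$, take $r$ and $v$ as in Lemma \ref{3.2}. Let $w_0\in G_2$ interchange $u,u'$ and fix their orthogonal complement. Then $Q(u-tu')=-t$ and $s_{u-tu'}=w_0a(t)$. Let $K$ be a compact open subgroup fixing $v$ and $\pi_2(w_0)v$. The map
$$
K\times\Z_2\to V_2,\qquad(k,t)\mapsto k(u-tu')
$$
is a submersion, so the image of the Haar measure is $\varphi(y)dy$ for some $\varphi\in C_c^\infty(V_2)$. With this $\varphi$, the inner product of \eqref{inter} with $\pi_2(w_0)v$ is a positive multiple of
$$
Z(s)=\int_{\Z_2}|t|^{s-n/2}\,(\pi_2(a(t))v,v)\,dt.
$$
Put $s_1=\frac n2-r-1$, so that $s_1\geq\frac n2-g-1$. By Lemma \ref{3.2} (2), $Z(s)$ converges for $\re s>s_1$ and is unbounded as $s$ decreases to $s_1$. It has period $2\pi i/\log2$, so it is also unbounded near the non-real point $s_1+2\pi i/\log 2$. All the other factors are holomorphic and non-zero at that point. Hence $M(s)$ has a non-real pole in $\re s>0$, a contradiction.
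\end{proof}

To compare different primes, we need a weak form of transfer to general linear groups.

\begin{Lemma}\label{4.2}
Let $\pi\subset\cA$ be irreducible. There are disjoint finite sets $I^+,I^-$, and for each $i\in I^+\cup I^-$ a real number $d_i$ and a unitary cuspidal automorphic representation $\rho_i$ of a general linear group, such that
\begin{equation}\label{transfer}
c(\pi_p)\cup\bigcup_{i\in I^-}p^{d_i}c(\rho_{i,p})=\bigcup_{i\in I^+}p^{d_i}c(\rho_{i,p})
\end{equation}
for almost all $p$. For $i\in I^-$, the representation $\rho_i$ is a character of $GL_1$ and $d_i\in\frac n2+\Z$.
\end{Lemma}
\begin{proof}
The main theorem of \cite{CFK} states that every irreducible cuspidal automorphic representation of a symplectic or split special orthogonal group has the same multisets $c$, at almost all places, as an automorphic representation of a general linear group. By \cite{La2}, these multisets have the form of the right hand side of \eqref{transfer}. The same is trivially true in rank zero.

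By the tower property \cite{Ra}, a cuspidal representation has non-zero global theta lifts to all sufficiently large members of a Witt tower, and its first non-zero lift is cuspidal. Let $\sigma$ be an irreducible summand of the first non-zero lift of $\pi$. If $n$ is even, $\sigma$ is a representation of a symplectic group, and we apply \cite{CFK} to it. If $n$ is odd, we lift $\sigma$ in turn to the tower of split odd orthogonal groups, and apply \cite{CFK} to a cuspidal constituent of the first non-zero lift, restricted to the special orthogonal group.

One or two applications of \eqref{satake} now give \eqref{transfer}. The signs in \eqref{satake} are values of quadratic Dirichlet characters, and all the multisets $D(k)$ which occur have $k\in\frac n2+\Z$.
\end{proof}

\begin{Proposition}\label{4.3}
Let $\pi\subset\cA$ be irreducible with $\Theta_g(\pi_2)\neq0$. There are an integer $r$ with $0\leq r\leq g+1$ and a Dirichlet character $\eta$ with $\eta^2=1$ such that $L^S(s,\pi\times\eta)$ has a pole at $s=\frac n2-r$ for all sufficiently large finite sets $S$.
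\end{Proposition}
\begin{proof}
Let $S\ni 2$ be so large that everything is unramified and \eqref{transfer} holds outside $S$. By Proposition \ref{4.1}, Lemma \ref{3.4} applies to $\pi_\ell$ for some prime $\ell\notin S$. Let $r$ be the integer which it provides, and put $\kappa=\frac n2-r-1$. Then $\kappa\geq\frac n2-g-2\geq2g+6$. Every exponent of $\pi_\ell$ greater than $g+1$ lies in $\frac n2+\Z$. The largest is $\kappa$, and it occurs once.

By \cite{JS}, the exponents of each $\rho_{i,p}$ lie in the open interval $(-\frac12,\frac12)$, and their sum is zero. Let $i\in I^+$ with $d_i\geq g+\frac32$. The exponents of $\ell^{d_i}c(\rho_{i,\ell})$ exceed $g+1$ and occur on the left of \eqref{transfer}, so they belong to $\frac n2+\Z$. As they lie in an open interval of length one, they all equal their mean $d_i$. Thus
$$
d_i\in\tfrac n2+\Z\qquad\text{whenever } d_i\geq g+\tfrac32 .
$$

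Now let $p\notin S$ be arbitrary. Every exponent in \eqref{transfer} greater than $\kappa-\frac12$ lies in an interval $(j-\frac12,j+\frac12)$ with $j\in\{\kappa,\kappa+1,\dots\}$. The exponents in this interval come precisely from $c(\pi_p)$ and from the terms with $d_i=j$, all of whose exponents lie there. So the number of exponents of $\pi_p$ in the interval does not depend on $p$. Taking $p=\ell$, we find that this number is $1$ for $j=\kappa$ and $0$ for $j>\kappa$.

Hence $|\kappa(\pi_p)-\kappa|<\frac12$. So Lemma \ref{3.4} applies to $\pi_p$, with the same integer $r$:
$$
c(\pi_p)=\epsilon_pD(\kappa)\cup B_p.
$$
Multiplying together the elements of \eqref{transfer} with exponents in $(\kappa-\frac12,\kappa+\frac12)$, we get $\epsilon_p=\eta(p)$, where $\eta$ is a product of central characters of the $\rho_i$ and their inverses. Since $\epsilon_p=\pm1$, we have $\eta^2=1$. Consequently
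$$
L^S(s,\pi\times\eta)=\prod_{j=0}^{2\kappa}\zeta^S(s-\kappa+j)\cdot\prod_{p\notin S}\prod_{\beta\in B_p}\big(1-\eta(p)\beta p^{-s}\big)^{-1}.
$$
The last product converges absolutely for $\re s>r+1$. At $s=\kappa+1$, the factor with $j=0$ has a pole and all the others are finite and non-zero.
\end{proof}

\section{Non-vanishing of global theta lifts}\label{S5}

We now convert the pole just found into a non-zero holomorphic theta lift of genus at most $g$.

\subsection{}\label{5.1}
For $\varphi\in C_c^\infty(V(\A_f)^m)$ and $f\in\cA$, define a holomorphic function on $\mathfrak H_m$ by
$$
\vartheta_m(\varphi\otimes f)(\tau)=\int_{G(\Q)\backslash G(\A_f)}f(h)\sum_{x\in V^m}\varphi(h^{-1}x)\,\ee\left(\tfrac12\tr(x\tau\,{}^tx)\right)dh.
$$
For $f$ in an irreducible $\pi\subset\cA$, this factors through
$$
\Theta_m(\pi)=\big(C_c^\infty(V(\A_f)^m)\otimes\pi\big)_{G(\A_f)}={\bigotimes_p}'\,\Theta_m(\pi_p),
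$$
where the restricted product is taken with respect to the vectors $\xi_p^0$ of \ref{2.2}. Let $\mathbf M_m$ be the direct sum, over all primes, of the local groups $M_m$. We need three standard properties of $\vartheta_m$.

(a) The function $\vartheta_m(\varphi\otimes f)$ is the classical form of the adelic theta lift with the Gaussian at the real place. By strong approximation for the symplectic group, one vanishes if and only if the other does. Hence the kernel of $\vartheta_m$ is $\mathbf M_m$-stable.

(b) The $G(\RR)$-invariant Schwartz functions on $V(\RR)^m$ are topologically generated by the Gaussian under the real metaplectic group. Hence the global theta lift of $\pi$ to genus $m$ is non-zero if and only if $\vartheta_m$ is non-zero on $\Theta_m(\pi)$.

(c) For $r\leq m$ and $\tau\in\mathfrak H_r$, the value of $\vartheta_m(\xi)$ at $\mathrm{diag}(iy1_{m-r},\tau)$ tends to $\vartheta_r(\res\xi)(\tau)$ as $y\to\infty$.

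We call an irreducible $\pi\subset\cA$ {\it relevant} if $\Theta_g(\pi_p)\neq0$ for all $p\in\Sigma$ and $\pi_p$ is spherical for all $p\notin\Sigma$. In this case $\pi_2$ has rank $2r(\pi)$ for some $r(\pi)\leq g$, by Lemma \ref{3.2}.

\begin{Theorem}\label{5.2}
Let $\pi\subset\cA$ be relevant. The least $m$ for which $\vartheta_m$ is non-zero on $\Theta_m(\pi)$ is $r(\pi)$. For every prime $p$, the representation $\Theta_{r(\pi)}(\pi_p)$ is irreducible and unitary.
\end{Theorem}
\begin{proof}
We use \cite[Theorem 1.1 (1)]{GJS}, which for even $n$ is due to M{\oe}glin \cite{Mo}. It asserts the following for a cuspidal representation $\pi$ of $G(\A)$ and a quadratic character $\eta$. If $L^S(s,\pi\times\eta)$ has a pole at $\frac n2-r>0$, then $\pi\otimes\chi$ has a non-zero theta lift to genus $r$, where $\chi$ is the product of $\eta$ composed with the spinor norm and a suitable automorphic sign character $\prod_v\det^{\,\epsilon_v}$, $\epsilon_v\in\{0,1\}$. By Proposition \ref{4.3}, this applies with some $r\leq g+1$.

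In particular, $\Theta_r(\pi_p\otimes\chi_p)\neq0$ for all $p$. By Lemma \ref{2.3}, $\chi_p$ is trivial for $p\in\Sigma$ and trivial on $K_p$ for $p\notin\Sigma$. Evaluating on reflections, we see that $\epsilon_p=0$ and that $\eta$ is unramified at $p$, for every prime $p$. Hence $\eta=1$. At the real place, every $x\in V(\RR)^r$ is fixed by a reflection, so no non-zero function on $V(\RR)^r$ transforms by $\det$. Hence $\epsilon_\infty=0$, and $\chi=1$.

By \ref{5.1} (b), there is thus a least $m$ with $\vartheta_m\neq0$ on $\Theta_m(\pi)$, and $m\leq g+1$. By the tower property, the image of $\vartheta_m$ consists of cusp forms. Fix $p$, and fix vectors at the other primes such that the resulting map from $\Theta_m(\pi_p)$ to adelic cusp forms is non-zero. Its image is unitary for the Petersson product, and admissible because the forms are holomorphic of weight $n/2$. So $\Theta_m(\pi_p)$ has an irreducible unitary quotient, and is irreducible by Proposition \ref{2.6} (1).

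Finally, $\Theta_{r(\pi)}(\pi_2)$ also has an irreducible unitary quotient, by Lemma \ref{3.2} (1). Proposition \ref{2.6} (3) forces $m=r(\pi)$.
\end{proof}

\section{Completeness of Riemann's relations}\label{S6}

The main theorems are now obtained by combining Theorem \ref{5.2} with the induced structure of the local lifts.

Let $\Pi$ be the set of isomorphism classes of relevant representations. For $\pi\in\Pi$, put $\cM_\pi=\Hom_{G(\A_f)}(\pi,\cA)$. The map $\vartheta_m$ is defined on
$$
E_m=\bigoplus_{r=0}^gE_m^{(r)},\qquad E_m^{(r)}=\bigoplus_{\pi\in\Pi,\ r(\pi)=r}\cM_\pi\otimes\Theta_m(\pi).
$$

\begin{Proposition}\label{6.1}
The map $\vartheta_g$ is injective on $E_g$.
\end{Proposition}
\begin{proof}
We first show that $\vartheta_r$ is injective on $E_r^{(r)}$. By Theorem \ref{5.2}, the $\mathbf M_r$-modules $\Theta_r(\pi)$ with $r(\pi)=r$ are irreducible. They have only scalar endomorphisms, and they are pairwise non-isomorphic by (T1). By \ref{5.1} (a), the kernel is therefore of the form $\bigoplus\cM'_\pi\otimes\Theta_r(\pi)$ with $\cM'_\pi\subset\cM_\pi$. Theorem \ref{5.2} applies to the image of every non-zero element of $\cM_\pi$, so $\cM_\pi'=0$.

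Now suppose that $\vartheta_g(\xi)=0$, where $\xi=\sum\xi^{(r)}$ is non-zero and $\xi^{(r)}\in E_g^{(r)}$. Let $r$ be the least index with $\xi^{(r)}\neq0$. By \ref{5.1} (a) and (c), we have $\vartheta_r(\res(h\xi))=0$ for all $h\in\mathbf M_g$. By Theorem \ref{5.2}, $\vartheta_r$ vanishes on $E_r^{(r')}$ for $r'>r$. The first part of the proof therefore gives
$$
\res(h\xi^{(r)})=0\qquad(h\in\mathbf M_g).
$$
Write the $\pi$-component of $\xi^{(r)}$ as $\xi_S\otimes\bigotimes_{p\notin S}\xi^0_p$, for a large finite set $S$. Each $\res\xi_p^0$ is the distinguished vector of $\Theta_r(\pi_p)$, which is non-zero by \ref{2.2}. So $\xi_S$ is annihilated by the tensor product, over $p\in S$, of the maps of Proposition \ref{2.6} (2). These are isomorphisms. Hence $\xi^{(r)}=0$, a contradiction.
\end{proof}

\begin{Theorem}\label{6.2}
Let $R$ be a subring of $\Q$ containing $\frac12$, and $n\geq6g+16$. The kernel of $\theta$ on $\cS(R^{n\times g})$ is spanned by the elements $\varphi-\gamma\varphi$ with $\varphi\in\cS(R^{n\times g})$ and $\gamma\in O_n(R)$.
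\end{Theorem}
\begin{proof}
These elements clearly lie in the kernel. For the converse, put
$$
\cS=\cS(R^{n\times g})=C_c^\infty(V(\A_\Sigma)^g),\quad G_\Sigma=G(\A_\Sigma),\quad K^\Sigma=\prod_{p\notin\Sigma}K_p .
$$
The group $\Gamma=O_n(R)$ is discrete and cocompact in $G_\Sigma$. Let $\theta(\varphi)=0$. We must show that the class $[\varphi]$ in the coinvariants $\cS_\Gamma$ is zero.

Choose a compact open subgroup $K\subset G_\Sigma$ fixing $\varphi$, and let $f\in\cA^{K^\Sigma}$ be the characteristic function of $G(\Q)KK^\Sigma$. Let $\xi$ be the class of $\varphi\otimes f$ in
$$
\big(\cS\otimes\cA^{K^\Sigma}\big)_{G_\Sigma}=\bigoplus_{\pi\in\Pi}\cM_\pi\otimes{\bigotimes_{p\in\Sigma}}'\,\Theta_g(\pi_p).
$$
Only relevant representations contribute here, by their definition. For $\pi\in\Pi$ and $p\notin\Sigma$, we have $\Theta_g(\pi_p)\neq0$ by Theorem \ref{5.2} and Proposition \ref{2.6} (2), so $\xi_p^0\neq0$. Hence tensoring with $\bigotimes_{p\notin\Sigma}\varphi_p^0$ embeds the above space in $E_g$. Under this embedding, $\vartheta_g(\xi)$ is a positive multiple of $\theta(\varphi)$. Proposition \ref{6.1} gives $\xi=0$.

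On the other hand, the map
$$
\cS\otimes\cA^{K^\Sigma}\to\cS_\Gamma,\qquad\varphi'\otimes f'\mapsto\int_{\Gamma\backslash G_\Sigma}f'(h)\,[h\varphi']\,dh
$$
is well defined, since the integrand is locally constant on a compact space. It is $G_\Sigma$-invariant. The restriction of $f$ to $G_\Sigma$ is the characteristic function of $\Gamma K$, so this map sends $\xi$ to a positive multiple of $[\varphi]$. Therefore $[\varphi]=0$.
\end{proof}

\begin{Theorem}\label{6.3}
Let $n\geq6g+16$.

$(1)$ Every homogeneous relation of degree $n$ among the theta constants with characteristics in $\Z[\frac12]^g$ belongs to the ideal generated by the relations {\rm (L)} and {\rm (R)} with such characteristics.

$(2)$ The scheme $\overline M_\infty$ over $\C$ is reduced and irreducible.

$(3)$ For any subring $R$ of $\Q$ containing $\frac12$, every homogeneous relation of degree $n$ among the theta constants with characteristics in $R^g$ belongs to the ideal generated by those of degree at most four.
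\end{Theorem}
\begin{proof}
In Theorem \ref{6.2}, it is enough to let $\gamma$ run over generators of $O_n(R)$. We take those of Lemma \ref{1.3} and look at the image of $\varphi-\gamma\varphi$ in $\cP_n$. It is zero if $\gamma$ is a permutation matrix. It lies in the ideal generated by (L) if $\gamma$ is a change of sign, and in the ideal generated by (R) if $\gamma=T$, by \ref{1.2}. For any $\gamma\in O_4(R)$, it lies in the ideal generated by the quartic relations attached to $\gamma$. This proves (1) and (3).

For (2), take $R=\Z[\frac12]$. Let $\mathfrak a\subset\cP$ be the ideal generated by (L) and (R), so that $\overline M_\infty=\Proj(\cP/\mathfrak a)$. Let $\mathfrak b$ be the ideal spanned by all homogeneous relations. It is prime, because the holomorphic functions on $\mathfrak H_g$ form an integral domain. By (1), $\mathfrak a$ and $\mathfrak b$ agree in all large degrees. Hence $\overline M_\infty=\Proj(\cP/\mathfrak b)$ is integral.
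\end{proof}

\section{Examples}\label{S7}

We close with two illustrations of Theorem \ref{6.3} (1).

\subsection{Relations of small degree}\label{7.1}
Let $F$ be a homogeneous relation of any degree $d$ among the theta constants with dyadic characteristics. For every form $F'$ of degree at least $6g+16-d$, the product $FF'$ is a consequence of (L) and (R). Thus every homogeneous identity among these theta constants can be proved from (L) and (R) after multiplication by $\theta[0,0]^{6g+16}$. The exponent depends neither on the identity nor on the denominators of its characteristics.

\subsection{Unimodular lattices}\label{7.2}
Let $L$ be a positive definite unimodular lattice of rank $n\geq5$. By strong approximation (see \cite{Kn}), $L\otimes\Z[\frac12]$ is isometric to $\Z[\frac12]^n$. After a choice of isometry, the characteristic function of $L^g$ defines a form of degree $n$ in the dyadic theta constants, whose value is the Siegel theta series of $L$ of genus $g$. Hence, for $n\geq6g+16$, every linear relation among the genus $g$ theta series of unimodular lattices of rank $n$ is a consequence of (L) and (R). For instance, the theta series of genus one of the $24$ even unimodular lattices of rank $24$ span a space of dimension two, and all the $22$ independent relations among them follow from (L) and (R).

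\end{document}
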